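\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{corr}[thmm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ol}{\overline}

\numberwithin{equation}{section}

\title{Hyperbolic Groups of Least Dimension with Exotic Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 2$ we construct infinitely many hyperbolic groups of cohomological dimension $n$ with a subgroup of type $F_{n-1}$ but not $F_n$. More generally, we prove a version of the Bestvina--Brady theorem for hyperbolic groups. We also construct a $3$-dimensional hyperbolic group with a non-hyperbolic subgroup that is the fundamental group of a finite aspherical $2$-complex. These dimensions are the least possible. Finally, we show that every torsion-free hyperbolic group embeds in a hyperbolic group that maps onto $\ZZ$ with kernel of type $F$.
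\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the ways in which a subgroup of a hyperbolic group can fail to be hyperbolic, and the dimensions in which they occur. Brady \cite{Brady}, Lodha \cite{Lodha} and Kropholler \cite{Krop} built $3$-dimensional non-positively curved cube complexes whose fundamental groups are hyperbolic and contain finitely presented subgroups not of type $F_3$. Kropholler obtained infinite families of these, and showed that branched covers of products of graphs give no hyperbolic examples in higher dimensions. Our first theorem gives examples in every dimension, with the range of finiteness properties that Bestvina and Brady \cite{BB} found in right-angled Artin groups.

\begin{thmm}\label{thmBB}
Let $L$ be a non-empty finite simplicial complex of dimension $n-1$. There is a compact non-positively curved cube complex $X_L$ of dimension $n$, with $\pi_1(X_L)$ hyperbolic, and an epimorphism $\pi_1(X_L)\to\ZZ$ whose kernel $H_L$ has the following properties. Here $k\geq 1$ and $R$ is $\ZZ$ or a field.
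\begin{enumerate}
\item $H_L$ is of type $FP_k(R)$ if and only if $\widetilde H_i(L;R)=0$ for all $i<k$. It is of type $FP(R)$ if and only if $L$ is $R$-acyclic.
\item $H_L$ is finitely presented if and only if $L$ is simply connected.
\end{enumerate}
\end{thmm}

\begin{corr}\label{corFn}
\begin{enumerate}
\item For all $2\leq k\leq n$ there are infinitely many pairwise non-isomorphic hyperbolic groups of cohomological dimension $n$ that map onto $\ZZ$ with kernel of type $F_{k-1}$ but not $F_k$.
\item There is a hyperbolic group of cohomological dimension $3$ with a subgroup that is of type $FP$ but is not finitely presented.
\end{enumerate}
\end{corr}

The same construction produces subgroups that have every finiteness property and still fail to be hyperbolic.

\begin{thmm}\label{thmF}
For every $n\geq 3$ there is a hyperbolic group $G=N\rtimes\ZZ$ of cohomological dimension $n$ such that $N$ is not hyperbolic and has a finite classifying space of dimension $n-1$. The group $G$ is the fundamental group of a compact non-positively curved cube complex of dimension $n$.

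In particular, there is a finite aspherical $2$-complex whose fundamental group is not hyperbolic and contains no Baumslag--Solitar group.
\end{thmm}

\begin{thmm}\label{thmEmb}
Let $H$ be a hyperbolic group with a finite classifying space of dimension $n$. Then $H$ is a retract of a hyperbolic group $G=N\rtimes\ZZ$ such that $H\leq N$, and $N$ and $G$ have finite classifying spaces of dimensions at most $n$ and $n+1$ respectively.
\end{thmm}

Every torsion-free hyperbolic group has a finite classifying space, so Theorem \ref{thmEmb} applies to all of them. The finiteness properties in these statements are the usual ones.

\begin{definition}
A group $G$ is of \emph{type $F_k$} if it has a classifying space with finitely many cells in dimensions at most $k$, and of \emph{type $F$} if it has a finite classifying space. It is of \emph{type $FP_k(R)$} if the trivial $RG$-module $R$ has a projective resolution that is finitely generated in degrees at most $k$. It is of \emph{type $FP(R)$} if $R$ has a resolution of finite length by finitely generated projectives. We omit $R$ when $R=\ZZ$.
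\end{definition}

For $k\geq 2$, type $F_k$ is equivalent to finite presentability together with type $FP_k$. It follows that a group of type $F_n$ and cohomological dimension at most $n$ is of type $F_k$ for all $k$. So the range $k\leq n$ in Corollary \ref{corFn} cannot be enlarged. The dimension $3$ in Corollary \ref{corFn}(2) and Theorem \ref{thmF} cannot be lowered either, by the following theorem.

\begin{thm}[Gersten, \cite{Gersten}]\label{gersten}
In a hyperbolic group of cohomological dimension at most $2$, every subgroup of type $FP_2$ is hyperbolic.
\end{thm}

Finitely generated subgroups of hyperbolic groups that are not finitely presented go back to Rips \cite{Rips}. After the work cited above, Llosa Isenrich, Martelli and Py \cite{LMP} found subgroups of type $F_3$ but not $F_4$. Llosa Isenrich and Py \cite{LP} then found subgroups of type $F_{n-1}$ but not $F_n$ for every $n$, inside complex hyperbolic lattices of dimension $2n$. Italiano, Migliorini and Ng \cite{IMN} recently obtained finitely presented kernels in every dimension $n\geq 3$, including the case $(k,n)=(3,4)$ of Corollary \ref{corFn}(1). To our knowledge the extremal case $k=n$ was known only for $n\leq 3$. Kropholler \cite{KropFP} constructed subgroups of type $FP_2$ that are not finitely presented, and asked whether $FP_2$ can be replaced by $FP_k$ for $2<k\leq\infty$. Corollary \ref{corFn}(2) shows that it can.

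The first non-hyperbolic subgroup of type $F$ is due to Italiano, Martelli and Migliorini \cite{IMM}. It comes from a fibred hyperbolic $5$-manifold; the subgroup has dimension $4$ and the ambient group has dimension $5$. Kudlinska \cite{Kud} gave non-hyperbolic subgroups of type $FP(\mathbb{Q})$ in every even rational dimension from $4$ upwards. The question of whether type $F$ examples exist in hyperbolic groups of dimension $3$ or $4$ is left open in the survey \cite{Guichard}, and Theorem \ref{thmF} answers it.

Our proofs use neither branched covers nor lattices. We build, by induction on $n$, a hyperbolic cube complex $A_n$ that fibres homotopically and can be attached to an $n$-cube once copies of $A_0,\dots,A_{n-1}$ have been attached to its faces. Attaching these \emph{caps} to all cubes of a complex $Z$ gives a hyperbolic substitute for $Z\times S^1$. The idea of modifying a complex one cell at a time with standard pieces comes from the Kan--Thurston theorem \cite{KT}, its cubical version by Leary \cite{Leary}, and Gromov's hyperbolisation \cite{Gromov}. Section \ref{seccap} sets up the capping procedure, Section \ref{secmain} constructs the caps, and Section \ref{secapp} deduces the theorems. The construction relies on the separability theorems of Agol and Wise and on a random choice, so the examples are not explicit.

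\section{Preliminaries}

\subsection{Cube complexes}

We refer to \cite{BH} for CAT(0) geometry and to \cite{HW, Wise} for cube complexes and their hyperplanes. Write $I=[0,1]$. Our complexes need not be connected, and two cubes may meet in more than one face.

\begin{definition}
An \emph{ordered complex} is a finite cube complex in which every $k$-cube has a chosen injective characteristic map from $I^k$. We require that its restriction to a face, with the remaining coordinates kept in order, is the chosen map of that face. Maps of ordered complexes commute with the characteristic maps. A \emph{hyperbolic complex} is a non-positively curved ordered complex in which every component has hyperbolic fundamental group.
\end{definition}

The cube $I^k$ is ordered. Subcomplexes, finite covers and products with $I$ of ordered complexes are ordered. By the flat plane theorem \cite[III.H.1.5]{BH}, a non-positively curved ordered complex is hyperbolic exactly when the universal covers of its components contain no isometrically embedded Euclidean plane.

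Let $X$ be non-positively curved, and let $\tilde X$ be the universal cover of a component. A subcomplex $Y\subset X$ is \emph{locally convex} if its vertex links are full subcomplexes of those of $X$. An \emph{elevation} of $Y$ is a component of its preimage in some $\tilde X$. Elevations of $Y$ are convex, and distinct ones are at distance at least $1$. A shortest edge path between two convex subcomplexes of $\tilde X$ crosses exactly the hyperplanes that separate them, once each. An edge path in $X$ is \emph{taut} if it lifts to a shortest edge path between two vertices of $\tilde X$.

A \emph{line} is a bi-infinite geodesic in $\tilde X$. A line $\ell$ is \emph{parallel} to a closed convex set $C$ if it lies in a bounded neighbourhood of $C$. We use the following consequences of convexity of the metric \cite[II.2]{BH}.
\begin{itemize}
\item If $\ell$ is parallel to $C$, then it is at constant distance from $C$. Its projection to $C$ is a line, and the two lines bound a flat strip.
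\item If $\ell$ is parallel to $C_1$ and $C_2$, and every path from $C_1$ to $C_2$ meets $C$, then $\ell$ is parallel to $C$.
\item If $\ell$ crosses a hyperplane, then it travels arbitrarily far from it on both sides. So the hyperplane meets every convex set to which $\ell$ is parallel.
\end{itemize}

\begin{definition}
A locally convex subcomplex $Y\subset X$ is \emph{malnormal} if no line is parallel to two distinct elevations of $Y$. It is \emph{isolated} if every line parallel to an elevation of $Y$ is contained in that elevation.
\end{definition}

Isolated subcomplexes are malnormal. Both properties pass to preimages in finite covers, and being isolated is transitive. If $Y$ and $X$ are connected and $Y$ is malnormal, then $\pi_1(Y)$ is a malnormal subgroup of $\pi_1(X)$. Indeed, the axis of a non-trivial element stabilising two elevations would be parallel to both.

\begin{notation}
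Given a space $X$ and a class $\phi\in H^1(X;\ZZ)$, we write $\ol X$ for the associated $\ZZ$-cover, which may be disconnected, and $t$ for its generating deck transformation. A space is \emph{$k$-finite} if it is homotopy equivalent to a finite complex of dimension at most $k$.
\end{notation}

\subsection{Graphs of cube complexes}

A \emph{graph of hyperbolic complexes} consists of a finite graph, a hyperbolic complex for each vertex, and a \emph{cylinder} $P_e\times I$ for each edge $e$. Each end of the cylinder is attached by an isomorphism onto a locally convex subcomplex of the appropriate vertex space. The total space is non-positively curved, and the universal cover of each component is a tree of elevated vertex spaces joined by elevated cylinders. The next lemma is the CAT(0) form of the analysis of annuli in \cite{BF}.

\begin{lem}\label{flats}
Suppose that the total space is not hyperbolic. Then there is a bi-infinite path without backtracking in one of these trees whose elevated cylinders $C_i$, $i\in\ZZ$, contain mutually parallel lines.
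\end{lem}

\begin{proof}
Let $\Pi$ be a flat plane. It does not lie in an elevated vertex space, so it meets some open elevated cylinder $\tilde P\times(0,1)$. The set $\Pi\cap(\tilde P\times I)$ is convex with non-empty interior. On it the $I$-coordinate agrees with an affine function $f$ on $\Pi$. The set $\Pi\cap(\tilde P\times(0,1))$ is open and closed in $\{0<f<1\}$, so the two are equal. Since $\tilde P$ contains no flat plane, $f$ is not constant. Hence this set is an open strip, of width at least $1$.

The strips coming from different cylinders are disjoint, so they are parallel. Each component of their complement lies in an elevated vertex space, so it is not a half-plane. The strips therefore form a bi-infinite sequence, and they lie in distinct cylinders. This gives the path.
\end{proof}

\begin{lem}\label{glue}
Let $X=X_1\cup X_2$, where $X_1$ and $X_2$ are non-positively curved ordered complexes and $Z=X_1\cap X_2$ is locally convex in both. Then $X$ is non-positively curved, and $X_1$ and $X_2$ are locally convex in $X$. Moreover:
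\begin{enumerate}
\item if $Z$ is isolated in $X_2$, then $X_1$ is isolated in $X$;
\item if $X_1$ and $X_2$ are hyperbolic and $Z$ is malnormal in $X_2$, then $X$ is hyperbolic.
\end{enumerate}
\end{lem}

\begin{proof}
A union of two flag complexes along a full subcomplex of each is a flag complex in which both are full. This proves the first assertion.

For (1), suppose that a line is parallel to an elevation of $X_1$, at positive distance. It bounds a flat strip with its projection $\ell_0$. The points of the strip that are close to $\ell_0$ but not on it avoid the preimage of $X_1$, so they lie in a single elevation of $X_2$. In this elevation, $\ell_0$ lies in an elevation of $Z$ and the nearby parallel lines do not. This is a contradiction.

For (2), $X$ is homotopy equivalent to the graph of complexes obtained by joining $X_1$ to $X_2$ with $Z\times I$. A path as in Lemma \ref{flats} would give two elevations of $Z$ in an elevation of $X_2$ that contain parallel lines.
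\end{proof}

\subsection{Separability}

Throughout, virtually special means virtually compact special in the sense of \cite{HW}. We only use this notion through the following two theorems.

\begin{thm}[Agol \cite{Agol}, Haglund--Wise \cite{HW}]\label{agol}
The fundamental group of a connected hyperbolic complex is virtually special. Quasiconvex subgroups of virtually special hyperbolic groups are separable.
\end{thm}

\begin{thm}[Bestvina--Feighn \cite{BF}, Kapovich \cite{Kap}, Wise {\cite[Theorem 13.3]{Wise}}]\label{comb}
Let $G=G_1\ast_H G_2$, where $G_1$ and $G_2$ are hyperbolic, $H$ is quasiconvex in both, and $H$ is malnormal in $G_2$. Then $G$ is hyperbolic, and $G_1$ and $G_2$ are quasiconvex in $G$. If $G_1$ and $G_2$ are virtually special, then so is $G$.
\end{thm}

We need one standard consequence.

\begin{lem}\label{spread}
Let $X$ be a connected hyperbolic complex and let $r>0$. Let $C\subset\tilde X$ be a hyperplane or an elevation of a locally convex subcomplex. Then $X$ has a finite connected regular cover in which any two distinct translates of $C$ at distance at most $r$ lie in different orbits of the fundamental group.
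\end{lem}

\begin{proof}
The stabiliser $H$ of $C$ acts cocompactly on $C$, so it is quasiconvex. The elements $g\notin H$ with $d(C,gC)\leq r$ form finitely many double cosets $HgH$. By Theorem \ref{agol}, some subgroup of finite index contains $H$ and misses these. Take its normal core.
\end{proof}

\section{Capping cube complexes}\label{seccap}

We define the capping procedure and the complexes $B_k$ together, by induction on dimension. Let $B_0$ be a point.

\begin{definition}
Suppose that for each $k<n$ we have an ordered complex $A_k$ containing $B_k$. Let $X$ be an ordered complex and let $Z\subset X$ be a subcomplex of dimension less than $n$. We form $X[Z]$ from $X$ by going through the cubes of $Z$ in order of increasing dimension. For a $k$-cube $\tau$, let $B_\tau$ be the union of $\tau$ with the caps on its proper faces. The characteristic map of $\tau$ identifies $B_\tau$ with $B_k$. We attach along it a new copy $A_\tau$ of $A_k$, called the \emph{cap} on $\tau$. Finally, put
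\[
A(Z)=Z[Z],\qquad B_n=I^n[\partial I^n].
\]
We call $I^n$ the \emph{central cube} of $B_n$.
\end{definition}

Thus $X[Z]=X\cup_Z A(Z)$. A map of ordered pairs $(X,Z)\to(X',Z')$ extends to a map $X[Z]\to X'[Z']$ that is an isomorphism on each cap. All of our results come from the following theorem.

\begin{thm}\label{caps}
Let $A_0$ be a circle with two edges, containing $B_0$ as a vertex, and let $\phi_0$ generate $H^1(A_0;\ZZ)$. There are connected hyperbolic complexes $A_n$ of dimension $n+1$ and classes $\phi_n\in H^1(A_n;\ZZ)$, for $n\geq 1$, such that:
\begin{enumerate}
\item $B_n$ is an isolated subcomplex of $A_n$;
\item $\phi_n$ restricts to $\phi_k$ on the cap on each $k$-face of the central cube, for $k<n$;
\item $\ol{A_n}$ is $n$-finite.
\end{enumerate}
\end{thm}

The three properties also hold for $A_0$. For the rest of this section we assume that $A_k$ and $\phi_k$ have been constructed for $k<n$, and $Z$ denotes an ordered complex of dimension less than $n$. Each lemma is proved by induction on the number of cubes of $Z$. If $\tau$ is a maximal cube of $Z$ and $Z'$ is obtained by removing its interior, then
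\begin{equation}\label{step}
X[Z]=X[Z']\cup_{B_\tau}A_\tau,\qquad A(Z)=A(Z')\cup_{A(\partial\tau)}A_\tau .
\end{equation}

\begin{lem}\label{capgeom}
Let $X$ be a hyperbolic complex and let $Z\subset X$. Then $X[Z]$ is a hyperbolic complex. The subcomplex $X$ is isolated in it, and so is $\sigma[Z\cap\sigma]$ for every cube $\sigma$ of $X$.
\end{lem}

\begin{proof}
Cubes are locally convex and have bounded elevations, which settles the case $Z=\emptyset$. In \eqref{step}, the complex $B_\tau=\tau[Z'\cap\tau]$ is isolated in $X[Z']$ by induction and in $A_\tau$ by hypothesis. By Lemma \ref{glue}, $X[Z]$ is hyperbolic and $X[Z']$ is isolated in it. By transitivity $X$ is isolated, and so is $\sigma[Z\cap\sigma]$ when $\tau\not\subset\sigma$.

If $\tau\subset\sigma$, then $X[Z]$ is the union of $\sigma[Z\cap\sigma]$ and $X[Z']$ along $\sigma[Z'\cap\sigma]$. By the previous paragraph applied to $\sigma$, the first piece is non-positively curved and the intersection is locally convex in it. By induction the intersection is isolated in the second piece. Now apply Lemma \ref{glue}(1).
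\end{proof}

Note that $Z$ is not required to be locally convex. Call a class in $H^1(X[Z];\ZZ)$ \emph{admissible} if it restricts to $\phi_k$ on the cap on each $k$-cube of $Z$.

\begin{lem}\label{capfibre}
Let $X$ be an ordered complex and let $Z\subset X$. Every class in $H^1(X;\ZZ)$ has a unique admissible extension to $X[Z]$. For every admissible class, $\ol{A(Z)}$ is $(\dim Z)$-finite.
\end{lem}

\begin{proof}
Let $k=\dim\tau$. The admissible extension to $X[Z']$ and the class $\phi_k$ on $A_\tau$ agree on $B_\tau$, by uniqueness for $\tau[\partial\tau]$. Since $B_\tau$ is connected, the Mayer--Vietoris sequence gives a unique common extension. By \eqref{step}, $\ol{A(Z)}$ is the union of a $(\dim Z)$-finite complex and a $k$-finite complex along a $(k-1)$-finite one. It is therefore homotopy equivalent to a finite double mapping cylinder of dimension at most $\dim Z$.
\end{proof}

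Let $\Gamma_Z=\pi_1(A(Z)/Z)$, with $\Gamma_\emptyset$ trivial. Cubes are contractible, so for a $k$-cube $\tau$ we have $\Gamma_{\partial\tau}=\pi_1(B_k)$ if $k\leq n$, and $\Gamma_\tau=\pi_1(A_k)$ if $k<n$. The next lemma needs no curvature assumption on $Z$.

\begin{lem}\label{capgroup}
The group $\Gamma_Z$ is hyperbolic and virtually special. For each subcomplex $Z_0\subset Z$, the map $\Gamma_{Z_0}\to\Gamma_Z$ is injective with quasiconvex image.
\end{lem}

\begin{proof}
We may assume that $Z_0\neq Z$, and choose the maximal cube $\tau$ so that $Z_0\subset Z'$. By van Kampen's theorem, $\Gamma_Z=\Gamma_{Z'}\ast_{\Gamma_{\partial\tau}}\Gamma_\tau$. By induction, $\Gamma_{\partial\tau}$ and $\Gamma_{Z_0}$ are quasiconvex subgroups of $\Gamma_{Z'}$. By hypothesis, $\Gamma_{\partial\tau}$ is a malnormal quasiconvex subgroup of $\Gamma_\tau$. Apply Theorems \ref{agol} and \ref{comb}.
\end{proof}

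\section{Construction of the caps}\label{secmain}

In this section we prove Theorem \ref{caps}. Fix $n\geq 1$ and assume that the caps of lower index exist. Write $B=B_n$. It is a connected hyperbolic complex of dimension $n$, with a unique admissible class $\phi$. For an ordered complex $X$ of dimension $n$, put
\[
X^\sharp=X[X^{(n-1)}].
\]
This is again $n$-dimensional, and it contains a copy $B_\sigma$ of $B$ for each $n$-cube $\sigma$ of $X$.

By Lemma \ref{capfibre}, only the lifts of these cubes $\sigma$ prevent the $\ZZ$-cover of $X^\sharp$ from being homotopically finite. We will cancel them by attaching a cylinder along each $B_\sigma$. The other ends of the cylinders must also be attached somewhere. So we need a complex that contains many copies of $B$, or of a finite cover of $B$, relative to its number of $n$-cubes. The proof has four stages.
\begin{enumerate}
\item Find a finite cover $P$ of $B$ with a malnormal subcomplex $Y$ that contains most cubes but obstructs most long paths.
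\item Glue many copies of $P$ along $Y$, and assemble a graph of complexes $E$.
\item Twist the attaching maps at random to remove all flat planes.
\item Cancel all but finitely many cells in a $\ZZ$-cover of $E$.
\end{enumerate}

\subsection{Two finite covers}

\begin{lem}\label{random}
Let $\epsilon,\delta>0$. There are a finite connected cover $B'\to B$, an integer $r$ and a finite non-empty family $(Y_\omega)_{\omega\in\Omega}$ of malnormal subcomplexes of $B'$ with the following properties, for $\omega$ uniformly random.
\begin{enumerate}
\item Each cube of $B'$ lies in $Y_\omega$ with probability at least $1-\epsilon$.
\item For each taut path $p$ of length $r$, the probability that $Y_\omega$ meets every hyperplane dual to an edge of $p$ is at most $\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
As $\tilde B$ is hyperbolic, its flat strips have width at most some $\kappa$. By Lemma \ref{spread} there is a finite connected cover $B^\circ$ of $B$ such that distinct hyperplanes of $\tilde B$ in one $\pi_1(B^\circ)$-orbit are more than $\kappa$ apart. Call these orbits \emph{colours}, and let $s$ be their number.

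An \emph{$i$-region} is a component of the complex obtained by deleting all open cubes that meet a hyperplane of colour $i$. This makes sense in every cover of $B^\circ$, and for each $i$ the $i$-regions are locally convex and partition the vertices. Hyperplanes of colour $i$ in $\tilde B$ do not cross each other. So all edges dual to one of them join the same two $i$-regions.

Choose an integer $l\geq 2s/\epsilon$, and then $r$ with $(1-1/l)^{r/s}\leq\delta$. By Lemma \ref{spread} there is a finite connected cover $B'$ of $B^\circ$ such that, for every $i$, distinct $i$-regions of $\tilde B$ at distance at most $r$ have distinct images in $B'$. Let $\Omega$ be the set of labellings of the regions of $B'$ by elements of $\ZZ/l$, regions of different colours being labelled separately. Call a region \emph{deleted} if its label is $0$. Let $Y_\omega$ consist of the cubes that have no vertex in a deleted region.

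A cube meets at most two regions of each colour, which gives (1). A taut path of length $r$ has at least $r/s$ edges of some colour $i$. Their endpoints lie in at least $r/s$ distinct $i$-regions of $B'$. If one of these is deleted, then the corresponding hyperplane misses $Y_\omega$. This gives (2).

Let $v$ be a vertex of a cube $c$. Every region that meets $c$ contains $v$ or a neighbour of $v$ in $c$. So $c$ lies in $Y_\omega$ whenever its edges at $v$ do, and $Y_\omega$ is locally convex.

Finally, consider a shortest edge path between two distinct elevations of $Y_\omega$. It passes through a lift of a deleted $i$-region, for some $i$. It enters and leaves this region across two distinct hyperplanes of colour $i$, and each of these separates the two elevations. A line parallel to both elevations would be parallel to both hyperplanes. These would then be at most $\kappa$ apart, which is false. So $Y_\omega$ is malnormal.
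\end{proof}

\begin{lem}\label{uniform}
Let $B'\to B$ be a finite connected cover. There are a finite cover $B''\to B$ that factors through $B'$, and a finite cover of $B^\sharp$ that is trivial over the subcomplex $B$ and is isomorphic to $B''\to B$ over every $B_\sigma$.
\end{lem}

\begin{proof}
Let $S$ be the vertex set of $B$. Let $T$ be the ordered complex whose $k$-cubes, for $k\leq n$, are the injective maps $\{0,1\}^k\to S$, with faces given by restriction. Recording the vertices of each cube gives a map $B\to T$, and hence a map $B^\sharp\to T^\sharp/T$. The symmetric group of $S$ acts on $T^\sharp/T$ fixing the base point. It permutes transitively the maps $B\cong B_\sigma\to T^\sharp/T$, where $\sigma$ ranges over the $n$-cubes of $T$.

By Lemma \ref{capgroup}, the group $\Gamma=\pi_1(T^\sharp/T)=\Gamma_{T^{(n-1)}}$ is hyperbolic and virtually special, and each of these maps embeds $\pi_1(B)$ in it quasiconvexly. Fix one such embedding. Since $\pi_1(B')$ is separable in $\Gamma$, there is a normal subgroup $\Gamma_0$ of finite index with $\Gamma_0\cap\pi_1(B)\leq\pi_1(B')$. Intersecting $\Gamma_0$ with its images under the symmetric group, we may assume that it is invariant. The corresponding cover of $T^\sharp/T$ then has isomorphic pullbacks $B''$ to all the $B_\sigma$. Its pullback to $B^\sharp$ is the cover we want.
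\end{proof}

\subsection{The complex \texorpdfstring{$E$}{E}}

Let $b$ be the number of $n$-cubes of $B$, and set
\[
q=3b^2,\qquad \Lambda=2^nqb,\qquad \epsilon=\frac1q,\qquad \delta=\frac{1}{2\Lambda^6}.
\]
Apply Lemma \ref{random} and then Lemma \ref{uniform}. Identify $\Omega$ with a cyclic group, and put $P=B''\times\Omega$. This is a finite cover of $B$, of degree $d$ say, on which $\Omega$ acts by deck transformations. It has $bd$ cubes of dimension $n$. Among them are the $d$ lifts of the central cube, which are pairwise disjoint and which we also call central.

Let $Y\subset P$ be the subcomplex that meets each $B''\times\{\omega\}$ in the preimage of $Y_\omega$. It is malnormal, and it omits at most $\epsilon bd$ of the $n$-cubes. Call a path in $P$ \emph{unobstructed} if $Y$ meets every hyperplane dual to it. By Lemma \ref{random}(2), every taut path $p$ of length $r$ in $P$ satisfies
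\begin{equation}\label{rare}
\#\{g\in\Omega : gp\text{ is unobstructed}\}\leq\delta|\Omega|.
\end{equation}

Let $K$ be the union of $q$ copies of $P$, all identified along $Y$. It has a folding map $K\to P$, and at most $bd+q\epsilon bd=2bd$ cubes of dimension $n$.

\begin{lem}\label{Kgeom}
The complex $K$ is hyperbolic, and each of the $q$ copies of $P$ is malnormal in it.
\end{lem}

\begin{proof}
Adding the copies one at a time, Lemma \ref{glue} gives hyperbolicity and local convexity. The universal cover of a component of $K$ is a tree of elevated copies of $P$, glued along elevations of $Y$. Two distinct elevations of the same copy are disjoint. So every path between them meets two fixed distinct elevations of $Y$ in some intermediate elevation of a copy of $P$. As $Y$ is malnormal in $P$, no line is parallel to both.
\end{proof}

Let $X\to B$ be a map of $n$-dimensional hyperbolic complexes. Pull the cover of Lemma \ref{uniform} back along $X^\sharp\to B^\sharp$, take the product with $\Omega$, and call the result $X^\natural$. It is a $d$-fold cover of $X^\sharp$ and contains $d$ disjoint copies of $X$. For each $n$-cube $\sigma$ of $X$, we identify the preimage of $B_\sigma$ with $P$ as a cover of $B$, and call it the \emph{port} $P_\sigma$.

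By Lemma \ref{capgeom}, $X^\natural$ is hyperbolic, and each port and the union of the copies of $X$ are isolated in it. A port meets each copy of $X$ in a single cube. Two ports $P_\sigma$ and $P_{\sigma'}$ can only meet if $\sigma$ meets $\sigma'$. We use two vertex spaces,
\[
\cK=(K\sqcup B)^\natural\qquad\text{and}\qquad\cD=P^\natural .
\]
\begin{itemize}
\item The complex $\cK$ has at most $2bd+b\leq 3bd$ ports. Its $d$ copies of $K$ are made from $qd=3b^2d$ copies of $P$, which we call its \emph{slots}.
\item The complex $\cD$ has $bd$ ports. We call a port \emph{critical} if it is indexed by one of the $d$ central cubes of $P$. The $d$ copies of $X=P$ in $\cD$ are its \emph{slots}.
\end{itemize}

Take one copy of $\cK$ and $3b$ copies of $\cD$. We join every port to a slot by an oriented edge, as follows.
\begin{itemize}
\item[($\alpha$)] The ports of $\cK$ are joined to distinct slots of the copies of $\cD$.
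\item[($\beta$)] The critical ports of each copy of $\cD$ are joined bijectively to its slots.
\item[($\gamma$)] The other ports of the copies of $\cD$ are joined to distinct slots of $\cK$.
\end{itemize}
The counts above show that there are enough slots. Call the resulting graph $\Theta_0$.

Let $m$ be a large integer, to be fixed in Lemma \ref{lll}. As free groups are residually finite, $\Theta_0$ has a finite cover $\Theta$ of girth greater than $6m$. It inherits the vertex spaces and the types of the edges. Each port carries exactly one edge, and each slot of a $\cK$ carries at most one. Each slot of a $\cD$ carries exactly one $\beta$-edge and at most one $\alpha$-edge.

Choose an element $g_e\in\Omega$ for each $\gamma$-edge $e$ of $\Theta$. Let $E$ be the graph of hyperbolic complexes over $\Theta$ with a cylinder $P\times I$ for each edge. The slot end of a $\gamma$-edge $e$ is attached by $g_e\colon P\to P$, and all other ends are attached by the identity. Then $E$ is a non-positively curved ordered complex of dimension $n+1$.

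\begin{lem}\label{Bisolated}
Each of the $d$ copies of $B$ in a vertex space $(K\sqcup B)^\natural$ is isolated in $E$.
\end{lem}

\begin{proof}
Let $\ell$ be parallel to an elevation $\tilde B$, lying in an elevated vertex space $\tilde V$. If $\ell\subset\tilde V$, then $\ell\subset\tilde B$. Otherwise $\ell$ is disjoint from $\tilde V$, and every path from $\ell$ to $\tilde B$ meets one particular elevated port or slot of $\tilde V$. This port or slot contains a line parallel to $\tilde B$, and that line must lie in $\tilde B$. But the copy of $B$ meets no slot, and meets each port in at most a cube.
\end{proof}

\subsection{Hyperbolicity of \texorpdfstring{$E$}{E}}

A \emph{turn} is a pair of distinct edges at a vertex of $\Theta$, of one of the following kinds:
\begin{itemize}
\item a \emph{port turn}: the edges start at ports $P_\sigma$ and $P_{\sigma'}$ with $\sigma\cap\sigma'\neq\emptyset$;
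\item a \emph{$\cD$-turn}: an $\alpha$-edge and a $\beta$-edge that end at the same slot;
\item a \emph{$\cK$-turn}: two $\gamma$-edges that end at slots in the same copy of $K$.
\end{itemize}
Each vertex of $K\sqcup B$ or $P$ lies in at most $qb$ cubes of dimension $n$. Hence each end of an edge belongs to at most $\Lambda$ turns. It is important that this bound does not depend on $d$.

A \emph{route} is a path $e_1,\dots,e_{6m}$ in $\Theta$ that traverses $e_1$ forwards and in which consecutive edges form turns. Its edges are distinct, by the choice of girth. They are traversed alternately forwards and backwards, so a route makes $3m$ turns at slots, separated by port turns.

\begin{lem}\label{manyturns}
Every route makes at least $m$ turns that are $\cK$-turns.
\end{lem}

\begin{proof}
Central cubes of $P$ are disjoint, so a port turn pairs a $\beta$-edge only with a $\gamma$-edge. It pairs an $\alpha$-edge only with an $\alpha$-edge. Hence after a $\cD$-turn of the form $(\alpha,\beta)$ the next turn at a slot is a $\cK$-turn, and after one of the form $(\beta,\alpha)$ it has the form $(\alpha,\beta)$. So any three consecutive turns at slots include a $\cK$-turn.
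\end{proof}

Given a route and a taut path $p_1$ of length $r$ in $P$, we carry $p_1$ along the route. That is, we define paths $p_i$ in the edge space $P$ of $e_i$ by the following rules for the turn $(e_i,e_{i+1})$.
\begin{itemize}
\item At a port turn, regard $p_i$ as a path in the first port. If it also lies in the second port, then $p_{i+1}$ is the same path read in that port. Otherwise $p_{i+1}$ is undefined.
\item At a $\cD$-turn, $p_{i+1}=p_i$.
\item At a $\cK$-turn, $p_{i+1}=g_{e_{i+1}}^{-1}g_{e_i}p_i$.
\end{itemize}
All the $p_i$ are taut, as ports are locally convex. Call the route \emph{bad} if, for some $p_1$, all the $p_i$ are defined and $g_{e_i}p_i$ is unobstructed at every $\cK$-turn $(e_i,e_{i+1})$.

\begin{lem}\label{lll}
For large $m$, the elements $g_e$ can be chosen so that no route is bad.
\end{lem}

\begin{proof}
We use the local lemma of Erd\H{o}s and Lov\'asz \cite{EL}. Suppose that each of finitely many events has probability at most $\rho$ and is mutually independent of all but at most $D\geq1$ of the others. If $4\rho D\leq 1$, then with positive probability none of them occurs.

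Choose the $g_e$ independently and uniformly. Fix a route and a path $p_1$. At a $\cK$-turn $(e_i,e_{i+1})$, the path $p_i$ and the conditions at all earlier turns depend only on the $g_{e_j}$ with $j<i$. Given these, $g_{e_i}p_i$ is unobstructed with probability at most $\delta$, by \eqref{rare}. By Lemma \ref{manyturns}, the route is bad with probability at most $\rho=\nu\delta^m$, where $\nu$ is the number of edge paths of length $r$ in $P$.

Whether a route is bad depends only on the $g_e$ along it. An edge lies on at most $6m\Lambda^{6m}$ routes, so we may take $D=36m^2\Lambda^{6m}$. Then $4\rho D=144\,\nu m^2 2^{-m}$. Since $\nu$ does not depend on $m$, this is less than $1$ for large $m$.
\end{proof}

Fix such a choice from now on.

\begin{prop}\label{Ehyp}
The complex $E$ is hyperbolic.
\end{prop}

\begin{proof}
Suppose not. Lemma \ref{flats} gives elevated cylinders $C_i=\tilde P_i\times I$, over edges $e_i$ of $\Theta$, and lines $\ell_i\subset\tilde P_i$ whose copies in the cylinders are mutually parallel. We will produce a bad route.

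We first show that $(e_i,e_{i+1})$ is a turn. The two cylinders are attached to elevated ports or slots of a vertex space $X^\natural$.
\begin{itemize}
\item Suppose that both are attached to ports. Ports are isolated, so the two elevations share a line. The ports are then distinct, because $C_i\neq C_{i+1}$ and a port carries only one edge. We have a port turn.
\item Suppose that one is attached to a port and one to a slot. Then the line in the slot lies in the port. This is impossible, since a port meets a slot in at most a cube.
\item Suppose that both are attached to slots. The preimage of $X$ is isolated, so both slots lie in one elevation of one copy of $X$. In $\cD$ this gives a $\cD$-turn. In $\cK$ the slots are distinct by Lemma \ref{Kgeom}, and we have a $\cK$-turn.
\end{itemize}
After reindexing, $e_1,\dots,e_{6m}$ is therefore a route.

Say that a taut path in $\tilde P_i$ \emph{shadows} $\ell_i$ if there is a line $\ell\subset\tilde P_i$ parallel to $\ell_i$ such that $\ell$ crosses every hyperplane dual to the path, and the path lies in every convex subcomplex containing $\ell$. To find such a path for $i=1$, take two distant points of $\ell_1$ and the cubes that contain them in their interiors. The first $r$ edges of a shortest edge path between these cubes shadow $\ell_1$. Let $p_1$ be their image in $P$. We show by induction that $p_i$ is defined and has a lift $\tilde p_i$ that shadows $\ell_i$.

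At a $\cD$-turn there is nothing to prove. At a port turn, $\ell$ lies in both elevated ports, because they are isolated. Their intersection is a convex subcomplex, so it contains $\tilde p_i$. Thus $p_{i+1}$ is defined, and the same lift shadows $\ell_{i+1}$.

At a $\cK$-turn, the folding map $K\to P$ lifts to a $1$-Lipschitz map of universal covers, which restricts to an isomorphism on each of the two elevated slots. The resulting isomorphism from the first to the second takes $\ell$ to a line parallel to $\ell_{i+1}$. It takes $\tilde p_i$ to a lift of $p_{i+1}$, which therefore shadows $\ell_{i+1}$. This completes the induction.

Finally, at a $\cK$-turn, some elevation $\tilde Y$ of $Y$ in the first elevated slot meets every path from that slot to the second. So $\ell$ is parallel to $\tilde Y$, and $\tilde Y$ meets every hyperplane crossed by $\ell$. Hence $g_{e_i}p_i$ is unobstructed. The route is bad, contrary to our choice.
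\end{proof}

\subsection{The infinite cyclic cover}

Give $B^\sharp$ the admissible class extending $\phi$, and pull it back to each vertex space. On every port and every slot, this class restricts to the pullback of $\phi$ to $P$, which is $\Omega$-invariant.

\begin{prop}\label{Efinite}
These classes extend to a class on $E$ for which $\ol E$ is $n$-finite.
\end{prop}

\begin{proof}
We replace $\ol E$ by a model with few types of cell, and then cancel cells in pairs, as in discrete Morse theory \cite{Forman}.

\medskip\noindent\emph{The cover.}
On $\ol P$, and on $\ol V$ for each vertex space $V$, choose a continuous \emph{height} function $h$ with $h(tx)=h(x)+1$. The height of a cube is the height of its centre. Each attaching map has a $\ZZ$-equivariant lift $\ol P\to\ol V$, which changes heights by a bounded amount. Fix these lifts, using the same one for two edges that end at the same slot.

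Let $u$ and $w$ be positive integers, to be chosen below. Attach cylinders $\ol P\times I$ to the spaces $\ol V$ by the fixed lifts, with two changes. At the port end of an $\alpha$-edge we compose with $t^{-u}$, and at the port end of a $\beta$-edge we compose with $t^{-w}$. The result is a $\ZZ$-cover $\ol E$ of $E$ whose class extends the given ones.

\medskip\noindent\emph{A model for $\ol P$.}
Let $P_0$ be obtained from $P$ by removing the interiors of its central cubes. It is a finite cover of $A(\partial I^n)$. By Lemma \ref{capfibre}, there are a finite complex $F$ of dimension at most $n-1$ and a cellular homotopy equivalence $\iota\colon F\to\ol{P_0}$.

Fix homotopies from $t\iota$ and $t^{-1}\iota$ to maps that factor through $\iota$. For one central cube $x$ in each $\ZZ$-orbit, fix a homotopy in $\ol{P_0}$ from $\partial x$ to a map that factors through $\iota$. For $t^kx$, we first use the translate of this homotopy to reach a map through $t^k\iota$. We then use translates of the first two homotopies to move the exponent to $0$, one step at a time. In this way the boundary of every central cube $x$ of $\ol P$ is homotoped in $\ol{P_0}$ to a map $\iota a_x$. The heights along this homotopy stay within a uniform distance of the interval between $0$ and $h(x)$.

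Let $M$ be obtained from $F$ by attaching an $n$-cell along each $a_x$, and give this cell the height $h(x)$. Extend $\iota$ to a homotopy equivalence $M\to\ol P$ by mapping a smaller concentric disc in the cell homeomorphically to $x$, and mapping the remaining collar by the homotopy.

\medskip\noindent\emph{A model for $\ol E$.}
At each slot of each $\ol\cD$, insert a new vertex space $\ol P$, called a \emph{junction}. Join it to the slot by a new cylinder, and reattach to the junction the cylinders that ended at the slot. Then replace $\ol P$ by $M$ in all cylinders and junctions. The resulting space $E^*$ is homotopy equivalent to $\ol E$.

For a vertex space $V=X^\natural$, let $V_0$ be the preimage of $A(X^{(n-1)})$. By Lemma \ref{capfibre}, $\ol{V_0}$ is $(n-1)$-finite. Every attaching map sends $F$ into $\ol{V_0}$, because $V_0$ contains the $(n-1)$-skeleton of $V$. So the spaces $\ol{V_0}$, the copies of $F$ in the junctions and the cylinders $F\times I$ form an $n$-finite subspace $E_0\subset E^*$.

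The $n$-cells outside $E_0$ are the \emph{junction cells} and the lifts of the $n$-cubes in the copies of $X$. Each of these cubes is a central cube of exactly one port, and we give it the type of the edge that starts at that port. Thus the $\alpha$-cubes are those in the copies of $\ol\cK$. The $\beta$-cubes are the central cubes of the slots of the copies of $\ol\cD$, and the $\gamma$-cubes are the other $n$-cubes of those slots.

The remaining cells of $E^*$ have dimension $n+1$, and there is one for each $n$-cell of $M$ in each cylinder. We list them according to the $n$-cells outside $E_0$ that their boundaries meet. There is a positive integer $c$, independent of $u$ and $w$, for which the following hold.
\begin{itemize}
\item Each $\alpha$-cube $x$ gives a cell $e(x)$ in an $\alpha$-cylinder. Its boundary runs once over $x$, and once over a junction cell whose height is within $c$ of $h(x)+u$.
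\item Each $\gamma$-cube $x$ gives a cell $e(x)$ in a $\gamma$-cylinder. Its boundary runs once over $x$. Otherwise it meets only $\alpha$-cubes, whose heights are within $c$ of the interval between $0$ and $h(x)$.
\item Each $\beta$-cube $x$ gives a cell $e^+(x)$ in a $\beta$-cylinder. Its boundary runs once over $x$, and once over a junction cell $z^+(x)$ whose height is within $c$ of $h(x)+w$.
\item Each $\beta$-cube $x$ gives a cell $e^-(x)$ in a new cylinder. Its boundary runs once over $x$, and once over a junction cell $z^-(x)$ whose height is within $c$ of $h(x)$. Otherwise it meets only $\gamma$-cubes, whose heights are within $c$ of the interval between $0$ and $h(x)$.
\end{itemize}
Here a boundary \emph{runs once over} a cell if a standard disc in the boundary sphere maps to the cell by a characteristic map, and the rest of the sphere misses the interior of the cell. Both $z^+$ and $z^-$ are bijections from the $\beta$-cubes to the junction cells.

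\medskip\noindent\emph{Cancellation.}
Put $u=4c+1$ and $w=16c+4$. Call a $\beta$-cube $x$ \emph{low} if $h(x)<-w/2$, and \emph{high} otherwise. Call a junction cell \emph{low} if it is $z^-(x)$ for a low $x$, and \emph{high} if it is $z^+(x)$ for a high $x$. Low junction cells have height less than $-w/2+c$ and high ones have height at least $w/2-c$, so none is both. A junction cell that is neither has height at most $w/2+c$ in absolute value, so there are finitely many of these. Let $E_1$ be their union with $E_0$. This is an $n$-finite space.

We pair off all cells outside $E_1$ as follows:
\[
\begin{array}{ll}
x\leftrightarrow e(x) & \text{if $x$ is an $\alpha$-cube or a $\gamma$-cube},\\[2pt]
x\leftrightarrow e^+(x),\quad z^-(x)\leftrightarrow e^-(x) & \text{if $x$ is a low $\beta$-cube},\\[2pt]
x\leftrightarrow e^-(x),\quad z^+(x)\leftrightarrow e^+(x) & \text{if $x$ is a high $\beta$-cube}.
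\end{array}
\]
Say that a paired $n$-cell \emph{depends on} the other $n$-cells outside $E_0$ whose interiors meet the boundary of its partner. Each cell depends on finitely many others. We claim that there is no infinite chain of dependencies. From any cube, a chain that does not stop reaches a junction cell within three steps. So it suffices to compare a paired junction cell $z$ with the next junction cell $z'$ in a chain.

Suppose that $z=z^-(x)$ is low. The chain may pass through $x$ to $z'=z^+(x)$. This cell is not high, since $z^+$ is injective, and $h(z')\geq h(z)+w-2c$. Otherwise the chain passes through a $\gamma$-cube and an $\alpha$-cube, and then
\[
h(z)+1\leq h(x)+u-3c\leq h(z')\leq u+3c<w/2-c .
\]
In both cases $z'$ is not high and $h(z')\geq h(z)+1$.

Suppose that $z=z^+(x)$ is high. The chain passes through $x$. It then goes either to $z^-(x)$ or through a $\gamma$-cube and an $\alpha$-cube. Since $h(x)\geq -w/2$, we have
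\[
h(z')\leq\max\{h(x),0\}+u+3c,\qquad h(z)\geq\max\{h(x),0\}+w/2-c .
\]
Hence $h(z')\leq h(z)-1$.

The heights of high junction cells are bounded below, so a chain reaches a junction cell that is not high, or stops. From then on it meets no high junction cell and the heights of its junction cells increase. The heights of low junction cells are bounded above, so the chain stops. This proves the claim.

We can therefore build $E^*$ from $E_1$ in countably many stages, adding a pair only when all the cells on which it depends are present. The boundary of each $(n+1)$-cell runs once over its partner, so each stage deformation retracts onto the one before. Thus $E_1\to E^*$ is a homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{caps}]
Choose a copy of $B=B_n$ as in Lemma \ref{Bisolated}. Let $A_n$ be the component of $E$ that contains it, and let $\phi_n$ be the restriction of the class in Proposition \ref{Efinite}. This component has dimension $n+1$, and it is hyperbolic by Proposition \ref{Ehyp}. Property (1) is Lemma \ref{Bisolated}. Property (2) holds because $\phi_n$ restricts to $\phi$ on $B$. Property (3) holds because $\ol{A_n}$ is a union of components of $\ol E$.
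\end{proof}

\section{Subgroups of hyperbolic groups}\label{secapp}

The lemmas of Section \ref{seccap} are now available in all dimensions. An admissible class on a connected complex with at least one cap is an epimorphism to $\ZZ$, because $\phi_0$ is.

\subsection{Prescribed finiteness properties}

Let $L$ be a finite flag complex with vertex set $S$. Let $C\subset I^S$ be the union of the faces at the origin spanned by the simplices of $L$. The cubes of $C$ that miss the origin form a cubical subdivision $L'$ of $L$, and $C$ is the cone on $L'$. The link of the origin is $L$, and every other vertex link is the join of a simplex with a link in $L$. So $C$ is non-positively curved and contractible. Ordering $S$ makes $C$ a hyperbolic complex and $L'$ an ordered complex.

\begin{proof}[Proof of Theorem \ref{thmBB}]
After barycentric subdivision, $L$ is flag. Put $X_L=C[L']$. It is a hyperbolic complex of dimension $n$, by Lemma \ref{capgeom}. Let $H_L$ be the kernel of its admissible class. Then $\ol{X_L}$ is a classifying space for $H_L$. It is obtained from $W=\ol{A(L')}$ by coning off one copy of $L$ for each integer, and $W$ is $(n-1)$-finite by Lemma \ref{capfibre}.

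Let $U$ be the preimage of $W$ in $\tilde X_L$. It is equivariantly homotopy equivalent to a free cocompact $H_L$-complex. Coning off disjoint copies of $L$ in $U$ gives the contractible space $\tilde X_L$. Hence $\widetilde H_i(U;R)$ is a direct sum of copies of $\widetilde H_i(L;R)$, and $U$ is simply connected if $L$ is. This proves that the conditions on $L$ in (1) and (2) are sufficient.

Conversely, $H_{i+1}(\ol{X_L},W;R)\cong\bigoplus_{\ZZ}\widetilde H_i(L;R)$, and $W$ has finitely generated homology. If $\widetilde H_i(L;R)\neq 0$, then $H_{i+1}(H_L;R)$ is not finitely generated, so $H_L$ is not of type $FP_{i+1}(R)$. This completes (1).

For the converse in (2) we follow the argument of \cite{BB, BG}. Suppose that $H_L$ is finitely presented. By (1), $L$ is connected, and hence so is $W$. Since $\pi_1(W)$ is finitely generated, finitely many of the cones suffice to kill the kernel of $\pi_1(W)\to H_L$. The union of $W$ with these cones has simply connected preimage $U'$ in $\tilde X_L$. Some cone point $v$ lies outside $U'$, while the base of its cone lies in $U'$. Geodesic projection from $\tilde X_L\smallsetminus\{v\}$ to the link of $v$ restricts to a homeomorphism on this base. So $L$ is a retract of $U'$, and is simply connected.
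\end{proof}

\subsection{Subgroups of type \texorpdfstring{$F$}{F}}

To detect non-hyperbolicity we use the following consequence of work of Sela \cite{Sela}, in the form given in \cite[Proposition 5.2]{DKM}.

\begin{thm}\label{sela}
If $N$ and some extension $N\rtimes\ZZ$ are both hyperbolic, then $N$ is virtually a free product of closed surface groups and a free group.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmF}]
Let $G=\pi_1(A_{n-1})$ and $N=\ker\phi_{n-1}$. By Theorem \ref{caps}, $G$ is hyperbolic and $N$ has a finite classifying space of dimension at most $n-1$.

As $B_{n-1}$ is locally convex in $A_{n-1}$, the group $N$ contains $H=\pi_1(\ol{B_{n-1}})$. The space $\ol{B_{n-1}}$ is aspherical. It is obtained from the $(n-2)$-finite space $\ol{A(\partial I^{n-1})}$ by attaching infinitely many $(n-1)$-cells. Since $n\geq 3$, the group $H$ is finitely generated, while $H_{n-1}(H;\ZZ)$ has infinite rank. In particular $N$ has cohomological dimension $n-1$. As $N$ is of type $F$, we have $H^n(G;\ZZ G)\cong H^{n-1}(N;\ZZ N)\neq 0$. So $G$ has cohomological dimension $n$.

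If $N$ were hyperbolic, then by Theorem \ref{sela} and the Kurosh subgroup theorem, each of its finitely generated subgroups would be of type $F_k$ for all $k$. The subgroup $H$ is not. Finally, a hyperbolic group contains no Baumslag--Solitar group, so the case $n=3$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmEmb}]
The group $H$ has a finite $n$-dimensional simplicial classifying space. Subdividing as above, we obtain a classifying space $Z$ that is an ordered complex. It need not be non-positively curved. We show that $A(Z)$ is aspherical with hyperbolic fundamental group, by attaching the caps to $Z$ one at a time as in \eqref{step}.

By Lemma \ref{capgroup}, the composite $\pi_1(B_\tau)\to\pi_1(Z[Z'])\to\Gamma_{Z'}$ is injective with undistorted image. The same is therefore true of the first map. Thus attaching $A_\tau$ glues two aspherical complexes along an aspherical subcomplex that is $\pi_1$-injective in both. The result is aspherical, and its fundamental group is hyperbolic by Theorem \ref{comb}.

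Let $G=\pi_1(A(Z))$, and note that $A(Z)$ has dimension $n+1$. Cubes are contractible, so we can retract $A(Z)$ onto $Z$ by mapping each cap in turn into its cube. Let $N$ be the kernel of the admissible class that vanishes on $Z$. Then $H\leq N$, and the classifying space $\ol{A(Z)}$ of $N$ is $n$-finite by Lemma \ref{capfibre}.
\end{proof}

\subsection{Euler characteristics}

As in \cite{Krop}, we tell our groups apart by their Euler characteristics.

\begin{prop}\label{euler}
We have $\chi(X_L)=1-\chi(L)$.
\end{prop}

\begin{proof}
The complex $A(L')$ is homotopy equivalent to the mapping torus of $t$ on the homotopically finite space $\ol{A(L')}$, so $\chi(A(L'))=0$. Now use $X_L=C\cup_{L'}A(L')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corFn}]
For (1), let $L$ be the wedge of $S^{k-1}$ with $j\geq 1$ copies of $S^{n-1}$. By Theorem \ref{thmBB}, $H_L$ is of type $F_{k-1}$ but not $F_k$. The proof of that theorem shows that $H_n(H_L;\ZZ)\neq 0$, so $\pi_1(X_L)$ has cohomological dimension exactly $n$. By Proposition \ref{euler} its Euler characteristic is $(-1)^k+(-1)^nj$, and different values of $j$ give non-isomorphic groups.

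For (2), let $L$ be a finite acyclic $2$-complex that is not simply connected, such as a spine of the punctured Poincar\'e homology sphere. Then $H_L$ is of type $FP$ and is not finitely presented. The group $\pi_1(X_L)$ has cohomological dimension at most $3$, and equality holds by Theorem \ref{gersten}.
\end{proof}

\begin{rem}
Theorem \ref{thmBB} also gives infinitely many commensurability classes of subgroups. For a prime $p$ and $k\geq 2$, let $L$ be obtained from $S^{k-1}$ by attaching a $k$-cell with degree $p$. Then $H_L$ is of type $F_{k-1}$ but not $F_k$, and it is of type $FP_k$ over a field exactly when the characteristic is not $p$. So these subgroups of $(k+1)$-dimensional hyperbolic groups are pairwise non-commensurable as $p$ varies.
\end{rem}

\end{document}
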